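\documentclass{amsart}
\usepackage{amsthm,amssymb}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{res}{Result}

\newcommand{\g}{\mathbf{g}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Pt}{\Psi_{\mathrm{tan}}}
\newcommand{\ang}{\mathrm{ang}}

\begin{document}

\title[Log Supercritical Yang-Mills-Higgs Equations]{Global Regularity For Log Energy-Supercritical Yang-Mills-Higgs Equations On Globally Hyperbolic Spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that smooth data of any size for the Yang-Mills-Higgs equations on a four-dimensional globally hyperbolic spacetime have a global smooth development when the Higgs potential is $P(\phi)\log^{a}(2+|\phi|^{2})$, where $0\le a<1$ and $P$ is any nonnegative invariant polynomial of degree at most six. No symmetry is assumed. The proof combines the dilation identity used by Struwe \cite{struwe} and Grillakis \cite{grill} with the light cone method of Eardley-Moncrief \cite{em} and Klainerman-Rodnianski \cite{kr}.
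\end{abstract}

\maketitle

\section{Introduction}

This paper is about the Cauchy problem for the Yang-Mills-Higgs equations
\begin{equation}
D^{\mu}D_{\mu}\phi=V'(\phi),\qquad D^{\mu}F_{\mu\nu}=\phi\diamond D_{\nu}\phi
\label{Eqn:YMH}
\end{equation}
on a smooth globally hyperbolic spacetime $(\mathcal{M},\g)$ of signature $(-+++)$. The structure group $G$ is a compact Lie group, whose Lie algebra $\mathfrak{g}$ carries an invariant inner product, and $G$ acts orthogonally on a finite-dimensional Euclidean space $W$. The unknowns are a connection $A$ on a principal $G$-bundle over $\mathcal{M}$, with curvature $F$, and a section $\phi$ of the associated bundle with fiber $W$. The derivative $D$ couples $A$ to the Levi-Civita connection. The antisymmetric map $\diamond:W\times W\to\mathfrak{g}$ is defined by $\langle v\diamond w,\xi\rangle=\langle\xi v,w\rangle$.

The potential $V:W\to\mathbb{R}$ is smooth and $G$-invariant, with gradient $V'$. We assume that it is defocusing, in the sense that
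\begin{equation}
V(w)\ge0,\qquad \langle V'(w),w\rangle\ge4V(w)-C_{V}\bigl(1+|w|^{\frac{11}{2}}\bigr)
\label{Eqn:Defoc}
\end{equation}
for some constant $C_V$. We measure its growth by a nondecreasing function $\ell\ge2$ such that
\begin{equation}
|V'(w)|\le(1+|w|^{5})\,\ell(|w|).
\label{Eqn:Growth}
\end{equation}
Our growth condition is
\begin{equation}
\lim_{s\to\infty}\frac{\ell(s)\log^{2}\ell(s)}{\log s}=0.
\label{Eqn:Slow}
\end{equation}
Let $P\ge0$ be an invariant polynomial of degree at most six. Since $\langle P'(w),w\rangle=6P(w)+O(1+|w|^{5})$, all three conditions hold for
\begin{equation}
V(w)=P(w)\log^{a}(2+|w|^{2}),\qquad0\le a<1.
\label{Eqn:Model}
\end{equation}

The role of the degree six is seen on the scalar equation
\begin{equation}
-\partial_{t}^{2}v+\triangle v=|v|^{p-1}v
\label{Eqn:Power}
\end{equation}
on $\mathbb{R}^{1+3}$. The map $v\mapsto\lambda^{\frac{2}{p-1}}v(\lambda t,\lambda x)$ sends solutions to solutions and preserves the energy exactly when $p=5$. Thus sextic potentials are energy-critical, and (\ref{Eqn:Model}) is barely supercritical if $P$ has degree six and $a>0$. Global regularity for (\ref{Eqn:Power}) with $p=5$ is due to Struwe \cite{struwe} for radial data and to Grillakis \cite{grill} in general; see also Shatah-Struwe \cite{ss}. Nakanishi \cite{nak} allowed non-coercive critical nonlinearities, and curved metrics are considered in \cite{zl,mondal}. Beyond the critical power, Tao \cite{taolog} treated the nonlinearity $v^{5}\log(2+v^{2})$ for radial data, and Shih \cite{shih} raised the power of the logarithm to $\frac43$ in the same class. Bulut-Dobson \cite{bd} weakened the symmetry assumption. Without symmetry, Roy \cite{roy} treated $v^{5}\log^{c}\log(10+v^{2})$ for small $c$, and Colombo-Haffter \cite{ch} treated $p=5+\delta$ with $\delta$ depending on the size of the data.

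For the system (\ref{Eqn:YMH}) on Minkowski space, Eardley-Moncrief \cite{em} proved global existence for quartic potentials, and Keel \cite{keel} reached the critical power. Chru\'sciel-Shatah \cite{cs} proved global existence for pure Yang-Mills fields on every globally hyperbolic spacetime; see also Ghanem \cite{ghanem}. Decay of large Yang-Mills-Higgs fields is studied by Taujanskas \cite{tauj} and Wei-Yang-Yu \cite{wyy}. We know of no earlier global regularity theorem for general data for the coupled system with a potential growing faster than $|\phi|^{6}$, even on Minkowski space. We prove one here, on an arbitrary background.

Fix a smooth spacelike Cauchy hypersurface $\Sigma$ and write $\J(p):=J^{-}(p)\cap J^{+}(\Sigma)$. This set is compact. By \emph{smooth data} we mean smooth values on $\Sigma$ of the spatial connection, the electric field, $\phi$ and its normal derivative, subject to the Gauss constraint, that is, the normal component of the second equation in (\ref{Eqn:YMH}). A \emph{development} is a smooth solution with these data on a relatively open set $\Omega'\subset J^{+}(\Sigma)$ such that $\Sigma\subset\Omega'$ and $\J(p)\subset\Omega'$ for all $p\in\Omega'$. The local theory is classical.

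\begin{prop}{\textbf{``Local existence''}}
Smooth data have a development. Two developments agree on their common domain, up to a gauge transformation.
\label{Prop:Local}
\end{prop}

Hence there is a maximal development, whose domain we call $\Omega$. We say that $q\in I^{+}(\Sigma)$ is \emph{accessible} if $\J(q)\setminus\{q\}\subset\Omega$. Only the size of the Higgs field can prevent the solution from reaching such a point.

\begin{prop}{\textbf{``Continuation criterion''}}
Assume that $V\ge0$ and that $q$ is accessible. If $|\phi|$ is bounded on the intersection of $\Omega$ with a neighborhood of $q$, then $q\in\Omega$.
\label{Prop:Crit}
\end{prop}

Our theorem is the following.

\begin{thm}
Let $(\mathcal{M},\g)$ be a smooth four-dimensional globally hyperbolic spacetime and let $V$ satisfy (\ref{Eqn:Defoc}), (\ref{Eqn:Growth}) and (\ref{Eqn:Slow}). Then for all smooth data on $\Sigma$ the system (\ref{Eqn:YMH}) has a smooth solution on the whole of $\mathcal{M}$, unique up to gauge transformations. In particular this holds for the potentials (\ref{Eqn:Model}).
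\label{Thm:Main}
\end{thm}

\begin{rem}
The potential need not control $|\phi|^{6}$. For instance $P$ may vanish on an unbounded cone. No bound on $V''$ and no condition on the data at spatial infinity are required.
\end{rem}

\begin{rem}
Condition (\ref{Eqn:Slow}) cannot be relaxed to $\ell(s)=O(s^{\delta})$ for any $\delta>0$. Indeed the wave systems for which Tao \cite{taoblow} proved blow-up satisfy (\ref{Eqn:Defoc}), with $G$ trivial. Our proof does not reach $a=1$ in (\ref{Eqn:Model}), and we do not claim that (\ref{Eqn:Slow}) is optimal.
\end{rem}

We next fix the notation near an accessible point $q$ and record the energy estimates. Choose a smooth orthonormal frame near $q$ whose timelike vector points to the \emph{past}. It defines normal coordinates $y=(t,x)$ centered at each $p$ near $q$, in which $t$ increases towards the past. Uniformly in $p$, the derivatives of the metric are bounded and
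\begin{equation}
\g_{\mu\nu}=\eta_{\mu\nu}+O(|y|^{2}),\qquad\partial\g_{\mu\nu}=O(|y|),\qquad\g_{\mu\nu}y^{\nu}=\eta_{\mu\nu}y^{\nu},
\label{Eqn:Normal}
\end{equation}
where $\eta$ is the Minkowski metric. Let $r:=|x|$ and $\omega:=x/r$. For a small fixed $r_{0}\le1$ we put
\[
K(p):=\{r\le t\le r_{0}\},\qquad C(p):=\{r=t\le r_{0}\},\qquad B_{t}:=\{t\}\times\{r\le t\}.
\]
Then $K(p)\subset\J(p)$ and $C(p)$ is a piece of the past light cone of $p$. We parametrize $C(p)$ by $x$ and integrate over it with respect to $dx$. Its generator is $L:=\partial_{t}+\partial_{r}$, and the derivatives tangent to it are $\bar{D}_{i}:=D_{i}+\omega_{i}D_{t}$. The last identity in (\ref{Eqn:Normal}) gives
\begin{equation}
\operatorname{grad}(t-r)=-L\quad\text{on }C(p).
\label{Eqn:Grad}
\end{equation}

We choose an open neighborhood $U$ of $q$ so small that the following two properties hold.
\begin{itemize}
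\item The sets $K(p)\cap\{t\ge r_{0}/2\}$, $p\in U$, lie in one compact set $\K\subset\Omega$.
\item The change of coordinates between any two centers in $U$ is close to the identity in $C^{1}(\{|y|\le4r_{0}\})$.
\end{itemize}
The set $\J(q)\setminus U$ is a compact subset of $\Omega$, and the causal relation is closed. So, after enlarging $\K$, there is a neighborhood $U'\subset U$ of $q$ such that
\begin{equation}
\J(p)\subset U\cup\K\qquad\text{for all }p\in U'.
\label{Eqn:Cover}
\end{equation}
We write $X\lesssim Y$ or $X=O(Y)$ for an inequality whose constant may depend on these choices, on $V$ and on the solution restricted to $\K$, but not on $p$. Norms of tensors are Euclidean norms of their components in the normal coordinates.

Let $u:=|\phi|$ and $\Psi:=(F,D\phi)$. On $C(p)$ let
\[
\Pt:=(\iota_{L}F,\ \iota_{L}{*F},\ \bar{D}\phi).
\]
The energy-momentum tensor
\begin{equation}
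\begin{split}
T_{\mu\nu}:={}&\langle F_{\mu\lambda},F_{\nu}{}^{\lambda}\rangle+\langle D_{\mu}\phi,D_{\nu}\phi\rangle\\
&-\g_{\mu\nu}\Bigl(\tfrac14\langle F_{\alpha\beta},F^{\alpha\beta}\rangle+\tfrac12\langle D_{\alpha}\phi,D^{\alpha}\phi\rangle+V(\phi)\Bigr)
\end{split}
\label{Eqn:T}
\end{equation}
is divergence free. The current $T(\partial_{t},\cdot)$ has density comparable to $e:=|\Psi|^{2}+V(\phi)$ on $B_{t}$ and to $|\Pt|^{2}+V(\phi)$ on $C(p)$, and its divergence is $O(e)$. Since $B_{r_{0}}\subset\K$, Gronwall's inequality gives, for $p\in U\cap\Omega$,
\begin{equation}
\sup_{0<t\le r_{0}}\int_{B_{t}}e\,dx+\int_{C(p)}|\Pt|^{2}\,dx\lesssim1.
\label{Eqn:Energy}
\end{equation}
Kato's inequality $|Xu|\le|D_{X}\phi|$ now shows that the restriction of $u$ to $C(p)$ is bounded in $H^{1}(\{r\le r_{0}\})$. The inequalities of Sobolev and Hardy give
\begin{equation}
\int_{C(p)}\Bigl(u^{6}+\frac{u^{2}}{r^{2}}\Bigr)dx\lesssim1.
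\label{Eqn:Cone}
\end{equation}
Integrating $L(r^{2}u^{2})$ along the generators, we also have
\begin{equation}
\int_{\partial B_{t}}u^{2}\lesssim\int_{C(p)\cap\{r\le t\}}r\Bigl(|\Pt|^{2}+\frac{u^{2}}{r^{2}}\Bigr)dx\lesssim t.
\label{Eqn:Bdry}
\end{equation}
Hardy's inequality on $B_{t}$, whose boundary term is $t^{-1}\int_{\partial B_{t}}u^{2}$, and Sobolev's inequality on $B_t$ therefore yield
\begin{equation}
\int_{B_{t}}\Bigl(|\nabla_{x}u|^{2}+\frac{u^{2}}{r^{2}}+u^{6}\Bigr)dx\lesssim1,\qquad0<t\le r_{0}.
\label{Eqn:Ball}
\end{equation}

The plan is as follows. Propositions \ref{Prop:Local} and \ref{Prop:Crit} are proved in Section \ref{Sec:Local}. In Section \ref{Sec:Main} we derive Theorem \ref{Thm:Main} from the next estimate, in which the maximum of the Higgs field appears on both sides.

\begin{prop}{\textbf{``Bound of the Higgs field''}}
Assume (\ref{Eqn:Defoc}) and (\ref{Eqn:Growth}), and let $q$ be accessible. There is a constant $C_{*}$ such that for every $p_{1}\in U'\cap\Omega$ the number $M:=\max_{\J(p_{1})}|\phi|$ satisfies
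\begin{equation}
M\le\exp\bigl(C_{*}\,\ell(M)\log^{2}\ell(M)\bigr).
\label{Eqn:Bound}
\end{equation}
\label{Prop:Bound}
\end{prop}

Section \ref{Sec:Bound} contains its proof, which takes place in the past cone of a point where the maximum is attained. A Kirchhoff type inequality bounds $u$ by an integral of $|V'(\phi)|$ over a light cone. Every term produced by the gauge field is controlled by the energy, so no gauge is chosen and no Strichartz estimate is used. The dilation identity bounds the angular energy on $B_{t}$ by the flux through the cone at scales near $t$. We find a range of scales where this flux is small by the pigeonhole principle, as Tao \cite{taobd} does for the critical scalar equation. On that range the nonlinear term can be absorbed, and this bounds $u$ all the way to the vertex. The idea of relying on the angular energy when the potential is not coercive goes back to Nakanishi \cite{nak}. The strategy of tracking how a critical estimate depends on the slowly growing factor is that of \cite{taolog,roy}. The Kirchhoff type inequality and a trace inequality are proved in the appendices.

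\section{Local existence and criterion for global existence}
\label{Sec:Local}

Here we prove Proposition \ref{Prop:Local} and Proposition \ref{Prop:Crit}.

\subsection{Proof of Proposition \ref{Prop:Local}}

We recall the standard reduction, since it is needed again below. By Bernal-S\'anchez \cite{bs} we may write $\mathcal{M}=\mathbb{R}\times\Sigma$ and $\g=-N^{2}d\tau^{2}+\gamma_{\tau}$, where $\tau$ increases to the future, its level sets are spacelike Cauchy hypersurfaces, and $\Sigma=\{\tau=0\}$. We identify the bundle with the pullback of its restriction to $\Sigma$ and impose $A_{\tau}=0$. Regard $(A,F,\phi,\psi)$ as independent unknowns and consider
\begin{equation}
\begin{aligned}
\partial_{\tau}A_{i}&=F_{\tau i},&\qquad D^{\mu}F_{\mu i}&=\phi\diamond\psi_{i},&\qquad D^{\mu}{*F}_{\mu i}&=0,\\
\partial_{\tau}\phi&=\psi_{\tau},&D^{\mu}\psi_{\mu}&=V'(\phi),&D_{\tau}\psi_{i}-D_{i}\psi_{\tau}&=F_{\tau i}\phi.
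\end{aligned}
\label{Eqn:First}
\end{equation}
This is a semilinear symmetric hyperbolic system whose characteristics are causal. By the usual theory (see \cite[Chapter 16]{taylor}), it has a smooth solution near $\Sigma$, a solution on $\J(p)$ is determined by its data on $\J(p)\cap\Sigma$, and a solution in a domain of dependence continues smoothly as long as it is bounded.

By (\ref{Eqn:First}), the quantity $\psi_{i}-D_{i}\phi$ and the difference between $F_{ij}$ and the curvature of $A$ are independent of $\tau$. They vanish initially, hence everywhere. The one-form $Z_{\nu}:=D^{\mu}F_{\mu\nu}-\phi\diamond D_{\nu}\phi$ then has only a $\tau$ component, and $D^{\nu}Z_{\nu}=-\phi\diamond V'(\phi)=0$ by the invariance of $V$. This is a homogeneous linear ordinary differential equation for $Z_{\tau}$, so the Gauss constraint propagates and (\ref{Eqn:YMH}) holds. Conversely every development can be put in the gauge $A_{\tau}=0$, where it solves (\ref{Eqn:First}). This gives uniqueness.

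\subsection{Proof of Proposition \ref{Prop:Crit}}

We adapt the argument of \cite{em}, in the gauge invariant form of \cite{kr,ghanem}. We take $U$ so small that $\phi$ is bounded on $U\cap\Omega$. Fix $p_{1}\in U'\cap\Omega$. By (\ref{Eqn:Cover}), $\phi$ is bounded on $\J(p_{1})$ independently of $p_{1}$. In this subsection the constants may depend on that bound.

\begin{itemize}

\item First step: the wave equation for $\Psi$. Let $p\in\J(p_{1})\cap U$ and $\Box:=D^{\mu}D_{\mu}$. We differentiate (\ref{Eqn:YMH}) and use the Bianchi identity. Since $\phi$, $V''(\phi)$ and the Riemann tensor are bounded, we get on $K(p)$
\begin{align*}
\Box F_{\mu\nu}&=-2[F_{\mu\lambda},F_{\nu}{}^{\lambda}]+2D_{\mu}\phi\diamond D_{\nu}\phi+O(|\Psi|),\\
\Box D_{\mu}\phi&=2F^{\lambda}{}_{\mu}D_{\lambda}\phi+O(|\Psi|).
\end{align*}
On $C(p)$ the three quadratic terms vanish when $\Pt=0$. Indeed in that case $F_{\mu\nu}=L_{\mu}\alpha_{\nu}-L_{\nu}\alpha_{\mu}$ with $L^{\mu}\alpha_{\mu}=0$, and $D_{\mu}\phi=L_{\mu}w$, while $[\alpha_{\lambda},\alpha^{\lambda}]=0$ and $w\diamond w=0$. Therefore
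\begin{equation}
|\Box\Psi|\lesssim(1+|\Psi|)|\Psi|\ \text{ on }K(p),\qquad|\Box\Psi|\lesssim(1+|\Pt|)|\Psi|\ \text{ on }C(p).
\label{Eqn:BoxPsi}
\end{equation}

\item Second step: $\Psi$ is bounded. Let $m(t):=\max_{B_{t}}|\Psi|$ and $\mathcal{N}(t):=\|D\Psi\|_{L^{2}(B_{t})}$. Put
\[
Q_{\mu\nu}:=\langle D_{\mu}\Psi,D_{\nu}\Psi\rangle-\tfrac12\g_{\mu\nu}\langle D_{\lambda}\Psi,D^{\lambda}\Psi\rangle,
\]
where the tensor indices of $\Psi$ are paired with the Euclidean product of the coordinates. This product has a bounded covariant derivative, so
\[
|\nabla^{\mu}Q_{\mu\nu}|\lesssim\bigl(|\Box\Psi|+(1+|F|)|\Psi|+|D\Psi|\bigr)|D\Psi|.
\]
By (\ref{Eqn:Energy}), $\|(1+|\Psi|)\Psi\|_{L^{2}(B_{t})}\lesssim1+m(t)$. The energy identity for $Q(\partial_{t},\cdot)$ thus gives
\[
\mathcal{N}(t)^{2}+\int_{C(p)\cap\{r\ge t\}}|\bar{D}\Psi|^{2}dx\lesssim1+\int_{t}^{r_{0}}\bigl(\mathcal{N}^{2}+(1+m)\mathcal{N}\bigr)dt',
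\]
and by Gronwall's inequality $\|\bar{D}\Psi\|_{L^{2}(C(p))}\lesssim1+\int_{0}^{r_{0}}m\,dt$. We insert this and (\ref{Eqn:BoxPsi}) in Proposition \ref{Prop:Kirch} of Appendix A. By (\ref{Eqn:Energy}) and the Cauchy-Schwarz inequality,
\begin{equation}
|\Psi(p)|^{2}\lesssim1+\int_{0}^{r_{0}}m(t)^{2}\,dt.
\label{Eqn:PsiPt}
\end{equation}
For $s\ge0$ let $Y(s)$ be the maximum of $|\Psi|$ on $\J(p_{1})\cap\{\tau\le s\}$. There is $c>0$, independent of $p$, such that $\tau\le\tau(p)-ct$ on $B_{t}$. So (\ref{Eqn:Cover}) and (\ref{Eqn:PsiPt}) imply $Y(s)^{2}\lesssim1+\int_{0}^{s}Y^{2}$. It follows that $|\Psi(p_{1})|\lesssim1$, that is, $\Psi$ is bounded on $U'\cap\Omega$.

\item Third step: continuation. Choose $\tau_{0}<\tau(q)$ close to $\tau(q)$, and then $q^{+}\in I^{+}(q)$ close to $q$, so that $\mathcal{O}:=J^{-}(q^{+})\cap\{\tau\ge\tau_{0}\}$ lies in $U'$ and its base $\mathcal{O}\cap\{\tau=\tau_{0}\}$ lies in $\Omega$. Solve (\ref{Eqn:First}) from this base on $\mathcal{O}\cap\{\tau<\tau_{1}\}$, with $\tau_{1}\le\tau(q^{+})$ as large as possible. The interior of this region lies in $\Omega$, by maximality of $\Omega$. Hence $\phi$ and $\Psi$ are bounded there, and so is $A$, since $\partial_{\tau}A_{i}=F_{\tau i}$. The continuation principle for (\ref{Eqn:First}) forces $\tau_{1}=\tau(q^{+})$. Thus $q\in\Omega$.

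\end{itemize}

\section{Proof of Theorem \ref{Thm:Main}}
\label{Sec:Main}

Reversing the time orientation leaves (\ref{Eqn:YMH}) unchanged, so it is enough to show that $\Omega=J^{+}(\Sigma)$. There are two steps.

\begin{itemize}

\item Every accessible point $q$ lies in $\Omega$. Let $C_{*}$ be given by Proposition \ref{Prop:Bound}. By (\ref{Eqn:Slow}) there is $M_{0}$ such that (\ref{Eqn:Bound}) fails for all $M>M_{0}$. Hence $|\phi|\le M_{0}$ on $U'\cap\Omega$, and Proposition \ref{Prop:Crit} applies.

\item Every $q'\in J^{+}(\Sigma)$ lies in $\Omega$. Otherwise $\J(q')\setminus\Omega$ is a nonempty compact set disjoint from $\Sigma$. Let $q$ minimize $\tau$ on it. The points of $\J(q)\setminus\{q\}$ belong to $\J(q')$ and have smaller $\tau$, so they lie in $\Omega$. Thus $q$ is accessible and not in $\Omega$, which contradicts the first step.

\end{itemize}

Uniqueness is contained in Proposition \ref{Prop:Local}.

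\section{Proof of Proposition \ref{Prop:Bound}}
\label{Sec:Bound}

We need the following estimate, whose proof is postponed to Subsection \ref{Subsec:Dil}. We denote by $\nabla^{\ang}$ and $D^{\ang}$ the parts of the spatial derivatives that are tangent to the spheres of constant $r$.

\begin{lem}{\textbf{``Dilation estimate''}}
Assume (\ref{Eqn:Defoc}) and let $p\in U\cap\Omega$. There is a positive measure $\nu$ on $(0,r_{0}]$, of total mass $\|\nu\|\lesssim1$, such that in the coordinates centered at $p$
\begin{equation}
\epsilon(t):=\int_{B_{t}}\Bigl(|\nabla^{\ang}u|^{2}+\frac{u^{2}}{r^{2}}\Bigr)dx\le\frac1t\int_{(0,t]}r\,d\nu(r),\qquad0<t\le r_{0}.
\label{Eqn:Dil}
\end{equation}
\label{Lem:Dil}
\end{lem}

We now turn to Proposition \ref{Prop:Bound}.

\medskip
\fbox{\textbf{Step 1}}
\medskip

Let $p_{0}\in\J(p_{1})$ be a point where $u=M$. If $p_{0}\in\K$ then $M\lesssim1$ and there is nothing to prove. By (\ref{Eqn:Cover}) we may therefore assume that $p_{0}\in U$. From now on the coordinates $(t,x)$, the balls $B_{t}$ and the function $\epsilon$ refer to the center $p_{0}$. Put
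\[
h(t):=\max_{B_{t}}u,\qquad0\le t\le r_{0}.
\]
This function is continuous and $h(0)=M$. Since $\J(p_{0})\subset\J(p_{1})$, we have
\begin{equation}
|V'(\phi)|\le\ell(M)(1+u^{5})\quad\text{on }\J(p_{0}).
\label{Eqn:Frozen}
\end{equation}

\medskip
\fbox{\textbf{Step 2}}
\medskip

We reduce the problem to an inequality for functions of one variable.

\begin{res}{\textbf{``Integral inequality''}}
There is $\Lambda$ with $100\le\Lambda\lesssim\ell(M)$ such that, whenever $t\ge0$, $\rho>0$ and $t+\rho\le r_{0}/2$,
\begin{equation}
h(t)\le\Lambda\rho^{-\frac12}+\Lambda\int_{0}^{\rho}\min\Bigl(s\,h(t+s)^{5},\ \frac{\epsilon(t+s)\,h(t+s)}{s}\Bigr)ds.
\label{Eqn:Int}
\end{equation}
\label{Res:Int}
\end{res}

\begin{proof}
Let $p\in B_{t}$. If $p\in\K$ then $u(p)\lesssim1$, which is covered by the first term. Otherwise $p\in U\cap\Omega$ by (\ref{Eqn:Cover}). Write $x'$ and $r'$ for the coordinates centered at $p$. We apply Proposition \ref{Prop:Kirch} to $\phi$. By (\ref{Eqn:Energy}) and (\ref{Eqn:Cone}),
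\[
\int_{C(p)}(1+|\Pt|)\frac{u}{r'}\,dx'+\|\bar{D}\phi\|_{L^{2}(C(p))}\lesssim1.
\]
Hence, by (\ref{Eqn:YMH}) and (\ref{Eqn:Frozen}),
\begin{equation}
u(p)\lesssim\ell(M)\Bigl(1+\int_{C(p)}\frac{u^{5}}{r'}\,dx'\Bigr).
\label{Eqn:Dom}
\end{equation}

For $0<s\le\rho$ let $S_{s}$ be the section of $C(p)$ at time $t+s$. The generators of $C(p)$ are past directed causal curves starting in $K(p_{0})$, so $S_{s}\subset B_{t+s}$. The change of coordinates between $p$ and $p_{0}$ is $C^{1}$-close to the identity. Therefore $r'$ is comparable to $s$ on $S_{s}$, the measure $dx'$ is comparable to $ds$ times the area measure of $S_{s}$, and $S_{s}$ becomes $C^{1}$-close to the unit sphere after a translation and a dilation by $s^{-1}$. We may thus apply Proposition \ref{Prop:Trace} of Appendix B. In view of (\ref{Eqn:Ball}) it gives $\int_{S_{s}}u^{4}\lesssim\epsilon(t+s)$. Since $S_{s}$ has area $O(s^{2})$,
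\[
\frac1s\int_{S_{s}}u^{5}\lesssim\min\Bigl(s\,h(t+s)^{5},\ \frac{\epsilon(t+s)\,h(t+s)}{s}\Bigr).
\]
On the rest of $C(p)$ we have $r'\ge\rho/2$. By H\"older's inequality and (\ref{Eqn:Cone}), that part contributes to the integral in (\ref{Eqn:Dom}) at most
\[
\|u\|_{L^{6}(C(p))}^{5}\Bigl(\int_{r'\ge\rho/2}\frac{dx'}{r'^{6}}\Bigr)^{\frac16}\lesssim\rho^{-\frac12}.
\]
As $\rho\le1$, we obtain (\ref{Eqn:Int}) with $\Lambda$ a fixed multiple of $\ell(M)$.
\end{proof}

\medskip
\fbox{\textbf{Step 3}}
\medskip

Next we find a range of times, not too close to the vertex, on which $\epsilon$ is small. Let
\[
\delta:=\frac{1}{100\,\Lambda\log\Lambda}.
\]

\begin{res}{\textbf{``A range of scales with small angular energy''}}
There is $R\in(0,r_{0}/2]$ such that
\begin{equation}
\epsilon(t)\le\delta\quad\text{for }\Lambda^{-4}R\le t\le R,\qquad\text{and}\qquad\log\frac1R\lesssim\Lambda\log^{2}\Lambda.
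\label{Eqn:Window}
\end{equation}
\label{Res:Window}
\end{res}

\begin{proof}
For $j\ge0$ let $R_{j}:=\frac{r_{0}}{2}\Lambda^{-4j}$ and $\nu_{j}:=\nu((R_{j+1},R_{j}])$. If $R_{j+1}\le t\le R_{j}$, then (\ref{Eqn:Dil}) gives
\[
\epsilon(t)\le\epsilon_{j}:=\nu_{j}+\sum_{i>j}\Lambda^{-4(i-j-1)}\nu_{i}.
\]
Summing the geometric series, $\sum_{j\ge0}\epsilon_{j}\le3\|\nu\|$. Hence $\epsilon_{j}\le\delta$ for some $j\le3\|\nu\|/\delta\lesssim\Lambda\log\Lambda$. We take $R:=R_{j}$.
\end{proof}

\medskip
\fbox{\textbf{Step 4}}
\medskip

Although $\epsilon$ is only known to be small on $[\Lambda^{-4}R,R]$, this is enough to control $h$ down to $t=0$.

\begin{res}{\textbf{``Bound up to the vertex''}}
We have
\begin{equation}
h(t)<8\Lambda(R-t)^{-\frac12},\qquad0\le t<R.
\label{Eqn:Barrier}
\end{equation}
\label{Res:Barrier}
\end{res}

\begin{proof}
The inequality holds for $t$ near $R$, because $h$ is continuous. If it fails somewhere, let $t$ be the largest time at which equality holds. Put
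\[
d:=R-t,\qquad H:=h(t)=8\Lambda d^{-\frac12},\qquad\rho:=\frac d4,\qquad\rho_{1}:=\frac{1}{\Lambda H^{2}}=\frac{d}{64\Lambda^{3}}.
\]
By the choice of $t$ we have $h\le2H$ on $[t,t+\rho]$. We estimate the right-hand side of (\ref{Eqn:Int}).

The first term equals $H/4$. On $0\le s\le\rho_{1}$ we use the first entry of the minimum, and the contribution is at most
\[
\Lambda(2H)^{5}\,\frac{\rho_{1}^{2}}{2}=\frac{16H}{\Lambda}\le\frac H4.
\]
If $\rho_{1}\le s\le\rho$, then
\[
R\ge t+s\ge\frac{t+d}{64\Lambda^{3}}\ge\Lambda^{-4}R,
\]
so that $\epsilon(t+s)\le\delta$. The second entry of the minimum bounds the contribution of these $s$ by
\[
2H\Lambda\delta\log\frac{\rho}{\rho_{1}}=\frac{2H\log(16\Lambda^{3})}{100\log\Lambda}\le\frac H4.
\]
Altogether $H\le\frac34H$, which is impossible.
\end{proof}

\medskip
\fbox{\textbf{Step 5}}
\medskip

We take $t=0$ in (\ref{Eqn:Barrier}) and find $M<8\Lambda R^{-\frac12}$. By (\ref{Eqn:Window}), the logarithm of the right-hand side is $O(\Lambda\log^{2}\Lambda)$. Since $\Lambda\lesssim\ell(M)$ and $\ell\ge2$, this proves (\ref{Eqn:Bound}).

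\subsection{Proof of Lemma \ref{Lem:Dil}}
\label{Subsec:Dil}

Let $X:=y^{\mu}\partial_{\mu}$ and
\[
\mathcal{P}_{\mu}:=T_{\mu\nu}X^{\nu}+\langle\phi,D_{\mu}\phi\rangle.
\]
By (\ref{Eqn:Normal}), $\nabla_{\mu}X_{\nu}=\g_{\mu\nu}+O(t^{2})$ on $K(p)$. The Yang-Mills part of (\ref{Eqn:T}) is trace free, so $T^{\mu}{}_{\mu}=-\langle D_{\mu}\phi,D^{\mu}\phi\rangle-4V(\phi)$. By (\ref{Eqn:YMH}) and (\ref{Eqn:Defoc}),
\[
-\nabla^{\mu}\mathcal{P}_{\mu}=4V(\phi)-\langle V'(\phi),\phi\rangle+O(t^{2}e)\lesssim1+u^{\frac{11}{2}}+t^{2}e.
\]
By (\ref{Eqn:Energy}), (\ref{Eqn:Ball}) and H\"older's inequality, the integral of the right-hand side over $B_{t}$ is $O(t^{\frac14})$.

Let $\kappa:=|\det\g|^{\frac12}=1+O(t^{2})$ and $C_{t}:=C(p)\cap\{r\le t\}$. We integrate $\partial_{\mu}(\kappa\mathcal{P}^{\mu})$ over the part of $K(p)$ between the vertex and $B_{t}$. In view of (\ref{Eqn:Grad}),
\begin{equation}
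-\int_{B_{t}}\kappa\,\mathcal{P}^{t}\,dx\le\int_{C_{t}}\kappa\,\mathcal{P}(L)\,dx+O(t^{\frac54}).
\label{Eqn:Stokes}
\end{equation}
Define
\[
I(t):=\int_{C_{t}}r\Bigl(|\Pt|^{2}+\frac{u^{2}}{r^{2}}\Bigr)dx+t^{\frac54}.
\]
On the cone $X=rL$, so $\mathcal{P}(L)=rT(L,L)+\langle\phi,D_{L}\phi\rangle$, and $T(L,L)=O(|\Pt|^{2})$ because $L$ is null. Hence the right-hand side of (\ref{Eqn:Stokes}) is $O(I(t))$.

On the left-hand side we may replace $\g$ by $\eta$ at the cost of $O(t^{3})$, by (\ref{Eqn:Energy}) and (\ref{Eqn:Ball}). The integrand becomes $tT_{tt}+x^{i}T_{ti}+\langle\phi,D_{t}\phi\rangle$. Since $r\le t$, the contributions of $F$ and of $V$ to it are nonnegative. We discard them and get
\begin{equation}
\int_{B_{t}}\Bigl(\frac t2\bigl(|D_{t}\phi|^{2}+|D_{r}\phi|^{2}+|D^{\ang}\phi|^{2}\bigr)+r\langle D_{t}\phi,\zeta\rangle\Bigr)dx\lesssim I(t),
\label{Eqn:Slice}
\end{equation}
where $\zeta:=D_{r}\phi+\phi/r$. From $|\zeta|^{2}=|D_{r}\phi|^{2}+r^{-2}\partial_{r}(ru^{2})$ we have
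\[
t\int_{B_{t}}|\zeta|^{2}dx=t\int_{B_{t}}|D_{r}\phi|^{2}dx+\int_{\partial B_{t}}u^{2}.
\]
The last term is $O(I(t))$ by (\ref{Eqn:Bdry}). So we may replace $|D_{r}\phi|^{2}$ by $|\zeta|^{2}$ in (\ref{Eqn:Slice}), and the Cauchy-Schwarz inequality gives
\begin{equation}
\int_{B_{t}}\bigl(t|D^{\ang}\phi|^{2}+(t-r)|\zeta|^{2}\bigr)dx\lesssim I(t).
\label{Eqn:Coerc}
\end{equation}

The first term controls $\nabla^{\ang}u$ by Kato's inequality. To use the second one, fix $\omega$ and let $f(r):=r\,u(t,r\omega)$. Then $f(0)=0$ and $|f'|\le|D_{r}(r\phi)|=r|\zeta|$. Write $f=f_{1}+f_{2}$ with $f_{1}(r):=f(\min(r,t/2))$. We apply Hardy's inequality to $f_{1}$. The function $f_{2}$ vanishes for $r\le t/2$ and satisfies $f_{2}(r)^{2}\le t\int_{t/2}^{r}f'^{2}$ for $r\ge t/2$. Hence
\[
\int_{0}^{t}\frac{f^{2}}{r^{2}}\,dr\lesssim\frac1t\int_{0}^{t}(t-r)f'^{2}\,dr.
\]
After integration in $\omega$, this and (\ref{Eqn:Coerc}) give $\epsilon(t)\lesssim I(t)/t$. So (\ref{Eqn:Dil}) holds with
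\[
d\nu:=C\Bigl(\int_{\mathbb{S}^{2}}\bigl(r^{2}|\Pt|^{2}+u^{2}\bigr)(r,r\omega)\,d\omega+r^{-\frac34}\Bigr)dr
\]
for a suitable constant $C$. Finally $\|\nu\|\lesssim1$ by (\ref{Eqn:Energy}) and (\ref{Eqn:Cone}).

\section{APPENDIX A}

This appendix contains the pointwise estimate used in Sections \ref{Sec:Local} and \ref{Sec:Bound}. It is a form of the Kirchhoff-Sobolev parametrix of Klainerman-Rodnianski \cite{kr}, which was applied to Yang-Mills-Higgs fields on Minkowski space in \cite{wyy}. We give a direct proof.

\begin{prop}{\textbf{``Kirchhoff type inequality''}}
Let $p\in U\cap\Omega$ and let $\psi$ be one of the fields $\phi$ and $\Psi$. Then, in the coordinates centered at $p$,
\begin{equation}
|\psi(p)|\lesssim1+\|\bar{D}\psi\|_{L^{2}(C(p))}+\int_{C(p)}\frac{|\Box\psi|+(1+|\Pt|)|\psi|}{r}\,dx.
\label{Eqn:Kirch}
\end{equation}
\label{Prop:Kirch}
\end{prop}

\begin{proof}
Let $\mathcal{R}$ be the curvature of $D$ on the bundle of which $\psi$ is a section, or on its dual. It is the sum of the actions of $F$ and of the Riemann tensor, so $|\iota_{L}\mathcal{R}|\lesssim1+|\Pt|$ on $C(p)$. Parallel transport along the generators is uniformly bounded, because $G$ acts by isometries.

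We use $v:=t-r$ and $x$ as coordinates. The corresponding covariant derivatives are $D_{t}$ and $\bar{D}_{i}$. By (\ref{Eqn:Grad}) we have $\g^{vv}=0$ and $\g^{vi}=-\omega^{i}$ on $C(p)$. Therefore, on $C(p)$,
\begin{equation}
\Box\psi=\g^{ij}\bar{D}_{i}\bar{D}_{j}\psi-\Bigl(2D_{L}+\frac2r-b\Bigr)D_{t}\psi-\mathcal{R}(\partial_{t},L)\psi+(\Box x^{i})\bar{D}_{i}\psi,
\label{Eqn:Split}
\end{equation}
where $b:=\Box v+2/r$. By (\ref{Eqn:Normal}), $\Box x^{i}=O(r)$, $b=O(r)$ and $\nabla b=O(1)$. Here and below, functions on $C(p)$ are viewed as functions of $x$. It follows that
\[
k(r\omega):=\exp\Bigl(-\frac12\int_{0}^{r}b(s\omega)\,ds\Bigr)
\]
satisfies $k=1+O(r^{2})$ and $\nabla k=O(r)$.

Choose a unit element $\theta$ of the dual fiber at $p$ with $\theta(\psi(p))=|\psi(p)|$, and extend it by $D_{L}\theta=0$. Let $Y$ be one of the three rotation fields on $C(p)$. Then $[L,Y]=0$, so $D_{L}D_{Y}\theta=\mathcal{R}(L,Y)\theta$. Moreover $|Y|\lesssim r$ and $D_{Y}\theta$ tends to zero at the vertex. Hence
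\[
|\bar{D}\theta|(r\omega)\lesssim\frac1r\int_{0}^{r}s\,(1+|\Pt|)(s\omega)\,ds.
\]
Hardy's inequality on each generator and (\ref{Eqn:Energy}) now give
\begin{equation}
\int_{C(p)}\frac{|\bar{D}\theta|^{2}}{r^{2}}\,dx\lesssim\int_{C(p)}(1+|\Pt|)^{2}\,dx\lesssim1.
\label{Eqn:Theta}
\end{equation}

Let $\chi(r)$ be smooth, equal to one for $r\le r_{0}/2$ and to zero near $r_{0}$. We apply $\lambda:=\chi k\theta/r$ to (\ref{Eqn:Split}) and integrate over $C(p)$. The left-hand side and the last two terms on the right are bounded by the right-hand side of (\ref{Eqn:Kirch}). For the second term, the identity $2\partial_{r}k+bk=0$ gives
\[
-\int_{C(p)}\lambda\Bigl(\Bigl(2D_{L}+\frac2r-b\Bigr)D_{t}\psi\Bigr)dx=2\int_{C(p)}\frac{\chi'k}{r}\,\theta(D_{t}\psi)\,dx=O(1),
\]
since the part of the cone where $\chi'\ne0$ lies in $\K$.

In the first term we integrate by parts once. The vertex does not contribute, because $\lambda=O(1/r)$ and $\bar{D}\psi$ is bounded near it. We have
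\[
-\bar{D}_{i}(\g^{ij}\lambda)=\frac{\chi\,\omega^{j}}{r^{2}}\,\theta+O\Bigl(1+\frac{|\bar{D}\theta|}{r}\Bigr).
\]
By (\ref{Eqn:Theta}), the error contributes $O(\|\bar{D}\psi\|_{L^{2}(C(p))})$. The main part contributes
\[
\int_{\mathbb{S}^{2}}\int_{0}^{r_{0}}\chi\,\partial_{r}\bigl(\theta(\psi)\bigr)\,dr\,d\omega=-4\pi|\psi(p)|+O(1).
\]
Collecting the terms, we obtain (\ref{Eqn:Kirch}).
\end{proof}

\section{APPENDIX B}

This appendix contains the trace inequality used in Result \ref{Res:Int}. The surface in it need not be centered at the origin, and may be much smaller than the ball.

\begin{prop}{\textbf{``Anisotropic trace inequality''}}
Let $u\ge0$ be a Lipschitz function on $B:=\{|x|\le t\}\subset\mathbb{R}^{3}$, and put
\[
E:=\int_{B}\Bigl(|\nabla u|^{2}+\frac{u^{2}}{r^{2}}\Bigr)dx,\qquad\epsilon:=\int_{B}\Bigl(|\nabla^{\ang}u|^{2}+\frac{u^{2}}{r^{2}}\Bigr)dx.
\]
Let $S\subset B$ be a surface which, after a translation and a dilation, lies in a fixed small $C^{1}$ neighborhood of the unit sphere. Then, with an absolute constant,
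\begin{equation}
\int_{S}u^{4}\lesssim\epsilon E.
\label{Eqn:Trace}
\end{equation}
\label{Prop:Trace}
\end{prop}

\begin{proof}
The function $u^{4}$ has a compactly supported Lipschitz extension $f$ to $\mathbb{R}^{3}$ with
\[
\|\nabla f\|_{L^{1}(\mathbb{R}^{3})}\lesssim\int_{B}u^{3}\Bigl(|\nabla u|+\frac ut\Bigr)dx\lesssim\|u\|_{L^{6}(B)}^{3}E^{\frac12}.
\]
The surface $S$ is covered by a bounded number of graphs with bounded slope. On each of them we integrate the derivative of $f$ in the vertical direction from infinity. This gives
\begin{equation}
\int_{S}u^{4}\lesssim\|u\|_{L^{6}(B)}^{3}E^{\frac12}.
\label{Eqn:Trace1}
\end{equation}
In particular (\ref{Eqn:Trace1}) holds for the spheres $\{r=s\}$, $0<s\le t$. On such a sphere we apply the two-dimensional embedding $W^{1,1}\subset L^{2}$ to $u^{3}$, and then the Cauchy-Schwarz inequality:
\[
\int_{r=s}u^{6}\lesssim\int_{r=s}u^{4}\ \int_{r=s}\Bigl(|\nabla^{\ang}u|^{2}+\frac{u^{2}}{r^{2}}\Bigr).
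\]
Integrating in $s$ and using (\ref{Eqn:Trace1}), we find $\|u\|_{L^{6}(B)}^{6}\lesssim\|u\|_{L^{6}(B)}^{3}E^{\frac12}\epsilon$. Thus $\|u\|_{L^{6}(B)}^{3}\lesssim\epsilon E^{\frac12}$, and (\ref{Eqn:Trace}) follows from (\ref{Eqn:Trace1}).
\end{proof}

\end{document}
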